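\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\EE}{\mathbb E}
\newcommand{\N}{\mathcal N}
\newcommand{\Sch}{\mathcal S}
\newcommand{\SSch}{\mathbb S}
\newcommand{\Sop}{\mathbf S}
\newcommand{\U}{\mathcal U}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\Th}{\mathcal T}
\newcommand{\Hone}{\mathcal H^1}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Time-periodic $N$-body scattering]{Asymptotic completeness for $N$-body Schr\"odinger equations with time-periodic potentials, for almost all coupling constants}
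\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{81U10, 35Q41}
\keywords{Asymptotic completeness, Floquet Hamiltonian, AC Stark effect}

\begin{abstract}
We prove asymptotic completeness for any number of quantum particles in $\R^d$, $d\ge3$, with time-periodic pair potentials, for almost all values of the coupling constants. Completeness holds whenever no proper subsystem is resonant at one of its thresholds, and this condition fails only on a null set. The potentials are smooth and decay faster than $|x|^{-d}$. They may be large and of either sign, and subsystems may have bound states. For almost all couplings we also show that there are finitely many channels, and that solutions with Schwartz data stay bounded in every Sobolev space. The results apply to the AC Stark effect.
\end{abstract}

\maketitle

\section{Introduction}

We study the long time behavior of $N$ particles in $\R^d$, $d\ge3$, with Hamiltonian
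\begin{align*}
-\sum_{i=1}^N\frac1{2m_i}\Delta_{x_i}+\sum_{i<l}v_{il}(t,x_i-x_l),\qquad v_{il}(t+1,\cdot)=v_{il}(t,\cdot).
\end{align*}
The standard example comes from charged particles in an alternating electric field. The problem of asymptotic completeness is to show that every solution breaks up into bound clusters which move freely.

Remove the center of mass and use the mass metric. The configuration space becomes $X=\R^{N-1}\otimes\R^d$ and, after rescaling the arguments of the potentials, the Hamiltonian becomes
\begin{align}
H(t)=-\Delta+\sum_{j=1}^mV_j(t),\qquad V_j(t,x)=v_j(t,e_j\cdot x).\label{ham}
\end{align}
Here $j$ labels the pairs, the $e_j$ are unit vectors spanning $\R^{N-1}$, and $e_j\cdot x\in\R^d$. No other property of the $e_j$ will be used. With $\T=\R/\mathbb Z$, we assume that for some $\rho>d$ and all $l,\beta$
\begin{align}
v_j\in C^\infty(\T\times\R^d;\R),\qquad|\partial_t^l\partial_y^\beta v_j(t,y)|\le C_{l,\beta}\langle y\rangle^{-\rho-|\beta|}.\label{vhyp}
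\end{align}

Cluster decompositions correspond to the subspaces of $\R^{N-1}$ spanned by subsets of $\{e_j\}$. The letters $a,b,c$ always denote such subspaces. They include $0$ and $a_{\max}=\R^{N-1}$. Put $X^a=a\otimes\R^d$, $X_a=a^\perp\otimes\R^d$, and
\begin{align*}
H^a(t)=-\Delta_{X^a}+\sum_{e_j\in a}V_j(t)\quad\mbox{on }L^2(X^a),\qquad H^0=0\quad\mbox{on }\mathbb C.
\end{align*}
Let $U(t,s)$ and $U^a(t,s)$ be the propagators of $H$ and $H^a$, and let $U_a(t,s)=U^a(t,s)\otimes e^{i(t-s)\Delta_{X_a}}$. The bound states of the subsystem $a$ are the eigenvectors of $U^a(1,0)$. Let $P^a$ be the orthogonal projection on their closed span. The wave operators are
\begin{align*}
W_a^\pm=\mathop{\mbox{s-lim}}_{t\to\pm\infty}U(0,t)U_a(t,0)(P^a\otimes1).
\end{align*}
In particular $W^\pm_{a_{\max}}=P^{a_{\max}}$. The system is \emph{asymptotically complete} if these limits exist and, for both signs,
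\begin{align}
L^2(X)=\bigoplus_a\Ran W_a^\pm.\label{AC}
\end{align}

For time-independent short-range potentials, \eqref{AC} is the theorem of Sigal and Soffer \cite{SS}; see also \cite{Graf}. It was preceded by results under non-resonance conditions or for generic couplings \cite{Faddeev}, \cite{Hagedorn}, \cite{Sigal}. For time-periodic potentials the case $N=2$ is due to Yajima \cite{Yajima} and Howland \cite{Howland}. Three particles were treated under additional assumptions by Korotyaev \cite{Kor} and Nakamura \cite{Nak}. For general $N$, M\o ller and Skibsted \cite{MS} developed the spectral theory, and Adachi \cite{Adachi} studied periodic electric fields of nonzero mean. The recent paper of Skibsted \cite{Sk} studies the short-range problem through a subspace of states of finite energy, and notes how little is known beyond two bodies. We know of no earlier proof of \eqref{AC} for a general class of large time-periodic potentials when $N\ge4$.

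We prove the following.

\begin{theorem}\label{intro1}
Let $N\ge2$, $d\ge3$. Let $v_j$ and $w_j$ satisfy \eqref{vhyp}, with $w_j>0$. For Lebesgue almost every $\kappa\in\R^m$, the system with potentials $v_j+\kappa_jw_j$ is asymptotically complete, and every $P^a$ has finite rank. Moreover, for every even $k\ge0$ and $\psi\in\Sch(X)$,
\begin{align}
\sup_{t,s\in\R}\ \sup_\xi\ \langle\xi\rangle^k\big|\widehat{U(t,s)\psi}(\xi)\big|\le C_k\|\psi\|_{W^{k,1}}.\label{momentum}
\end{align}
In particular, all Sobolev norms of $U(t,0)\psi$ are bounded in time.
\end{theorem}

\begin{remark}
Taking $v_j=0$ gives the result for almost all coupling constants in front of given potentials of one sign. We do not prove completeness for the exceptional couplings. These could include all the points with $\kappa_1=\dots=\kappa_m$. Nor do we treat $d\le2$, singular potentials, or $1<\rho\le d$.
\end{remark}

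The exceptional set is described by a spectral condition. The Floquet Hamiltonian of the subsystem $c$ and its set of thresholds are
\begin{align*}
K^c=-i\partial_t+H^c(t)\quad\mbox{on }L^2(\T\times X^c),\qquad\Th^c=\bigcup_{a\subsetneq c}\sigma_p(K^a).
\end{align*}
The eigenfunctions of $K^c$ with eigenvalue $\lambda$ are the functions $e^{i\lambda t}U^c(t,0)\phi$ with $U^c(1,0)\phi=e^{-i\lambda}\phi$. We call $\lambda\in\R$ \emph{regular} for $K^c$ if there is a sequence $\epsilon_\nu\downarrow0$ such that
\begin{align*}
\sup_\nu\big|\big(f,(K^c-\lambda-i\epsilon_\nu)^{-1}g\big)\big|<\infty\quad\mbox{for all }f,g\in C_0^\infty(\T\times X^c).
\end{align*}
The inner product $(\cdot,\cdot)$ is antilinear in the first entry. A regular point is not an eigenvalue. We call $c$ \emph{non-resonant} if every point of $\Th^c$ is regular for $K^c$. This is the analogue of the familiar two-body condition that zero is neither an eigenvalue nor a resonance.

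\begin{theorem}\label{intro2}
Assume \eqref{vhyp}. If every $c\ne a_{\max}$ is non-resonant, then the system is asymptotically complete. If $a_{\max}$ is also non-resonant, then every $P^a$ has finite rank and \eqref{momentum} holds.
\end{theorem}

Here is the application to the AC Stark effect.

\begin{corollary}\label{stark}
Let $\mathbf E\in C^\infty(\T;\R^d)$ have mean zero, and let $q_i\in\R$. Let $v_{il}$ and $w_{il}>0$ be independent of time and satisfy \eqref{vhyp}. For almost every $(\kappa_{il})$, the system
\begin{align*}
\sum_{i=1}^N\Big(-\frac{\Delta_{x_i}}{2m_i}-q_i\mathbf E(t)\cdot x_i\Big)+\sum_{i<l}(v_{il}+\kappa_{il}w_{il})(x_i-x_l)
\end{align*}
is asymptotically complete. Here the field is retained in the cluster Hamiltonians.
\end{corollary}

We close with the obstacle and the way around it. The propagation estimates of \cite{SS}, \cite{Graf} use conservation of energy to bound the momenta. For \eqref{ham} only the energy modulo $2\pi$ is conserved, and the particles might gain energy without limit in repeated collisions. We therefore estimate the collisions directly.

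A related approach is the method of Chong, Dong, Grillakis, Machedon and Zhao \cite{CDGMZ} for the Hartree-Fock-Bogoliubov system. They estimate a forcing term $v(x-y)\Lambda(x,y)$ by $\|v\|_{L^1}$ times a ``collapsing'' norm, which measures the restrictions of $\Lambda$ to the planes $x-y=\mathrm{const}$. They also transfer estimates between directions which meet at an angle by a lower triangular change of variables. Related mixed norm estimates appear in \cite{IO}, \cite{Hong}, \cite{CGMZ}.

Our argument has analogues of these two devices, but replaces the $L^2$ norm along the planes by a norm $\E$ which is reproduced after every collision. The resulting estimate is
\begin{align*}
\|e^{it\Delta_{X_a}}V_ju\|_\E\lesssim\langle t\rangle^{-d/2}\|u\|_\E,\qquad e_j\notin a,\quad t\ge0.
\end{align*}
The decay comes only from the free motion of the clusters. Their internal dynamics need only be \emph{bounded} on $\E$, which is compatible with bound states and with time dependence. This permits an induction over subsystems. The induction also controls commutators with derivatives, and these take the place of the energy.

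\section{Statement of the main estimate}\label{statement}

We write $p=-i\nabla$ and $u(x)=\int e^{ix\cdot\xi}\hat u(\xi)d\xi$. For a real symmetric matrix $B$ on a Euclidean space $Y$, let $T_B=e^{-iBp\cdot p}$. Define
\begin{align*}
\|u\|_\E=\sup_{B\ge0}\|T_Bu\|_{L^\infty},\qquad\mbox{so that}\quad\|u\|_{L^\infty}\le\|u\|_\E\le\|\hat u\|_{L^1}.
\end{align*}
Let $\E(Y)$ be the closure of $\Sch(Y)$ in the Banach space of tempered distributions with finite norm. For $B\ge0$, $T_B$ is a contraction of $\E(Y)$, strongly continuous in $B$.

Let $A$ be a bounded operator on $\E(X^c)$. Suppose that $A\otimes1$ extends to a bounded operator on $\E(X)$, and that its conjugate by the translation through $y\in X$ is a strongly $C^k$ function of $y$. The derivatives at $y=0$ are the iterated commutators $\ad^\beta(A\otimes1)$ with $\partial_x$. Put
\begin{align*}
\|A\|_{\N^k}=\sum_{|\beta|\le k}\frac1{\beta!}\|\ad^\beta(A\otimes1)\|_{\E(X)\to\E(X)}.
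\end{align*}
This norm is submultiplicative by the Leibniz rule. It is unchanged if $A$ is regarded as an operator on a larger space $X^{c'}$. By Lemma \ref{elementary} below it dominates the operator norm on $\E(X^c)$, so the operators of finite norm form a Banach algebra.

\begin{theorem}\label{mainthm}
Assume \eqref{vhyp}, and assume that every $a\subset c$, including $c$, is non-resonant. Then $P^c$ has finite rank, its range lies in $\Sch(X^c)$, and for every $k$
\begin{align}
\sup_{t\ge s}\|U^c(t,s)\|_{\N^k}<\infty.\label{mainest}
\end{align}
\end{theorem}

The proof treats at the same time the reversed system, with potentials $v_j(-t,y)$. Its objects are marked by $\sharp$. The antiunitary map $u(t,x)\mapsto\overline{u(-t,x)}$ intertwines $K^c$ and $K^{c\sharp}$. Thus the two systems have the same eigenvalues, thresholds and regular points. If $A^T$ is the transpose with respect to $\int fg$, then
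\begin{align}
U^\sharp(t,s)=\overline{U(-t,-s)}=U(-s,-t)^T.\label{reverse}
\end{align}

We use the following result, which holds under much weaker assumptions than \eqref{vhyp}.

\begin{theorem}[M\o ller-Skibsted \cite{MS}]\label{MSthm}
The eigenvalues of $K^c$ outside $\Th^c$ have finite multiplicity and can accumulate only at points of $\Th^c$. If $\phi\in L^2(X^c)$, $U^c(1,0)\phi=e^{-i\lambda}\phi$ and $\lambda\notin\Th^c$, then $e^{\delta|x|}\phi\in L^2$ for some $\delta>0$.
\end{theorem}

\begin{lemma}\label{schwartz}
$U^c(t,s)$ preserves $\Sch(X^c)$, with seminorm bounds which grow polynomially in $|t-s|$. The functions $\phi$ of Theorem \ref{MSthm} belong to $\Sch(X^c)$.
\end{lemma}

\begin{proof}
The operators $p$ and $x-2(t-s)p$ commute with $i\partial_t+\Delta$. Their iterated commutators with the potential are bounded by powers of $\langle t-s\rangle$. Induction on the number of factors gives the first statement. The same argument shows that $(x-2p)^\beta U^c(1,0)\phi\in L^2$ for all $\beta$ if all $x^\beta\phi$ are in $L^2$. For our eigenfunction this says that $e^{-i|x|^2/4}\phi$ has all its derivatives, as well as all its moments, in $L^2$.
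\end{proof}

We also need a limiting absorption principle which remains valid at embedded eigenvalues. Estimates of this kind go back to \cite{MS}. The form needed here is proved in Section \ref{LAPsection}. Let $P_\lambda$ be the projection on $\ker(K^c-\lambda)$.

\begin{proposition}\label{LAP}
Assume that $P^a$ has finite rank and range in $\Sch(X^a)$ for all $a\subsetneq c$. If $\lambda\notin\Th^c$ and $f,g\in C^\infty(\T;\Sch(X^c))$, then
\begin{align*}
\sup_{\epsilon>0}\big|\big(f,(K^c-\lambda-i\epsilon)^{-1}(1-P_\lambda)g\big)\big|<\infty.
\end{align*}
\end{proposition}

\section{Estimates at an angle}

In this section $Y=Y'\oplus Y''$ is an orthogonal splitting, with variables $y=(y',y'')$. We write $|f\rangle\langle g|$ for the operator $u\mapsto f\int gu$.

\begin{lemma}\label{elementary}
Translations and multiplication by $e^{i\xi\cdot y}$ are isometries of $\E(Y)$. If $f,g$ are functions on $Y'$ and $h$ is a function on $Y''$, then
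\begin{align}
&\|fu\|_{\E(Y)}\le\|\hat f\|_{L^1}\|u\|_{\E(Y)},\label{mult}\\
&\sup_{y'}\|u(y',\cdot)\|_{\E(Y'')}\le\|u\|_{\E(Y)},\label{collapse}\\
&\|f\otimes h\|_{\E(Y)}\le\|\hat f\|_{L^1}\|h\|_{\E(Y'')},\label{tensor}\\
&\big\|(|f\rangle\langle g|\otimes1)u\big\|_{\E(Y)}\le\|\hat f\|_{L^1}\|g\|_{L^1}\|u\|_{\E(Y)}.\label{rankone}
\end{align}
The map $h\mapsto e^{-|y'|^2}\otimes h$ is an isometry.
\end{lemma}

\begin{proof}
$T_B$ commutes with translations, and
\begin{align*}
|T_B(e^{i\xi\cdot y}u)|(y)=|T_Bu|(y-2B\xi).
\end{align*}
This gives the first statement and \eqref{mult}. For \eqref{collapse}, use matrices $B$ which act only on $Y''$. For \eqref{tensor}, note that $T_B(1\otimes h)=1\otimes T_{B_{22}}h$, where $B_{22}\ge0$ is the block of $B$ on $Y''$, and superpose modulations of $1\otimes h$. The last two statements follow from \eqref{collapse} and \eqref{tensor}.
\end{proof}

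The next lemma is the basis of the paper. Its proof uses a triangular change of variables similar to that of \cite[Lemma 3.1]{CDGMZ}, and the left side of \eqref{collapse} is analogous to the collapsing norm.

\begin{lemma}\label{angle}
Let $v,\hat v\in L^1(Y')$, with $\dim Y'=d$. Let $B_0\ge0$, and assume that its block on $Y'$ is at least $\theta I$, $\theta>0$. Then
\begin{align*}
\|T_{B_0}(vu)\|_{\E(Y)}\le(4\pi\theta)^{-d/2}\|v\|_{L^1}\sup_{y'}\|u(y',\cdot)\|_{\E(Y'')}.
\end{align*}
\end{lemma}

\begin{proof}
By density and continuity, it suffices to estimate $\|T_B(vu)\|_{L^\infty}$ for $u\in\Sch$ and invertible $B\ge B_0$. Factor
\begin{align*}
B=L\begin{pmatrix}B_{11}&0\\0&B'\end{pmatrix}L^T,\qquad L=\begin{pmatrix}1&0\\M&1\end{pmatrix},\qquad M=B_{21}B_{11}^{-1}.
\end{align*}
Here $B_{11}\ge\theta I$. The essential point is that $B'=B_{22}-B_{21}B_{11}^{-1}B_{12}$ is again positive. The convolution kernel of $T_B$ is
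\begin{align*}
k_B(y)=\det(4\pi iB)^{-1/2}e^{iB^{-1}y\cdot y/4}=k_{B_{11}}(y')\,k_{B'}(y''-My').
\end{align*}
Integrating first in $y''$, we get
\begin{align*}
T_B(vu)(x)=\int k_{B_{11}}(x'-y')\,v(y')\,\big[T_{B'}u(y',\cdot)\big]\big(x''-M(x'-y')\big)\,dy'.
\end{align*}
The first factor is at most $(4\pi\theta)^{-d/2}$ in absolute value, and the last is at most $\|u(y',\cdot)\|_{\E(Y'')}$.
\end{proof}

We return from $\E$ to $L^2$ by duality.

\begin{lemma}\label{dual}
Let $k$ be even and $g,u\in\Sch(X^c)$. Then
\begin{align*}
\Big|\int g\,Au\Big|\lesssim\|A\|_{\N^k}\|g\|_{W^{k,1}}\|\langle\xi\rangle^{-k}\hat u\|_{L^1}.
\end{align*}
If $2k>\dim X$, the last factor is $\lesssim\|u\|_{L^2}$.
\end{lemma}

\begin{proof}
Write $u=(1-\Delta)^{k/2}h$. Then $Au$ is a linear combination of terms $\partial^\gamma(\ad^\beta A)h$ with $|\beta|+|\gamma|\le k$. Move $\partial^\gamma$ onto $g$ and use $\|(\ad^\beta A)h\|_{L^\infty}\lesssim\|A\|_{\N^k}\|\hat h\|_{L^1}$.
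\end{proof}

\section{Preliminary estimates for the cluster expansion}\label{prelim}

Fix $c\ne0$ and $k$, and write $\N=\N^k$. Throughout this section we assume that
\begin{align}
\begin{aligned}
&\mbox{the conclusion of Theorem \ref{mainthm} holds for all $a\subsetneq c$,}\\
&\mbox{for the given system and for the reversed one.}
\end{aligned}\label{IH}
\end{align}
We work on $X^c$ and write $H,U,K$ for $H^c,U^c,K^c$. Accordingly $U_a$ now denotes $U^a\otimes e^{i(t-s)\Delta}$ with the Laplacian of $X^c\ominus X^a$. Let $I_a=\sum_{e_j\in c\setminus a}V_j$. By \eqref{mult} the Dyson series converge in $\N$, and
\begin{align}
\|U_a(t,s)\|_\N\le e^{C(t-s)},\qquad a\subset c,\quad t\ge s.\label{local}
\end{align}

It will be useful to damp the bound states. Let $P$ be either $0$ or $P^c$. The second choice is allowed only if $P^c$ is known to have finite rank and range in $\Sch$. The projections $P(t)=U(t,0)PU(0,t)$ are periodic, and the propagator of
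\begin{align*}
\Sop=\partial_t+iH(t)+P(t)
\end{align*}
is
\begin{align}
\U(t,s)=U(t,s)\big(1-P(s)+e^{s-t}P(s)\big).\label{damped}
\end{align}

We use the Weinberg-van Winter equation \cite{Weinberg}, \cite{vW}, in time-dependent form. Define integers $\mu_a$, $a\subsetneq c$, by downward recursion from
\begin{align}
\sum_{a:\ b\subset a\subsetneq c}\mu_a=1\quad\mbox{for every }b\subsetneq c.\label{mobius}
\end{align}
Put
\begin{align*}
D(t,s)=\sum_{a\subsetneq c}\mu_aU_a(t,s),\qquad J(t,s)=-\sum_{a\subsetneq c}\mu_aU_a(t,s)\big(iI_a(s)+P(s)\big).
\end{align*}
Write $(Z*Z')(t,s)=\int_s^tZ(t,r)Z'(r,s)dr$ and $Q=J*J$. Compare $\U$ with each $U_a$ by Duhamel's formula, and add with weights $\mu_a$. The result is
\begin{align}
\U=D+J*\U=D+J*D+Q*\U.\label{WvW}
\end{align}

\begin{lemma}\label{decay}
For $t\ge s$, and for $g$ in a bounded subset of $\Sch(X^c)$,
\begin{align*}
\|D(t,s)\|_\N\lesssim1,\qquad\|D(t,s)g\|_\E+\|J(t,s)\|_\N+\|Q(t,s)\|_\N\lesssim\langle t-s\rangle^{-d/2}.
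\end{align*}
\end{lemma}

\begin{proof}
The first bound is \eqref{IH}. Let $e_j\in c\setminus a$, and let $\pi$ be the orthogonal projection on $c\ominus a$. Then $\pi e_j\ne0$. Apply Lemma \ref{angle} with
\begin{align*}
Y=X,\qquad Y'=e_j\otimes\R^d,\qquad B_0=(t-s)\pi\otimes1,\qquad\theta=(t-s)|\pi e_j|^2.
\end{align*}
For $t-s\le1$ use \eqref{mult} instead. Commutators of $T_{B_0}v$ with $\partial_x$ only differentiate $v$, and $U^a$ is bounded in $\N$. Hence
\begin{align*}
\|U_a(t,s)\,v(e_j\cdot x)\|_\N\lesssim\langle t-s\rangle^{-d/2}\|v\|_{W^{k+d+1,1}}.
\end{align*}
This handles $U_aI_a$. Every $a\subsetneq c$ misses some $e_j\in c$, and a Schwartz function is $\langle e_j\cdot x\rangle^{-2d}$ times another Schwartz function. This handles $U_ag$ and, by \eqref{rankone}, $U_aP$. The bound for $Q$ follows since $d\ge3$.
\end{proof}

Let $\mathcal K$ be the closure in $\N$ of the operators on $X^c$ with Schwartz kernel. By \eqref{rankone}, it is separable, and finite sums of operators $|f\rangle\langle g|$ with $f,g\in C_0^\infty$ are dense in it. It is stable under multiplication on either side by $U_a(t,s)$, $t\ge s$, and by $V_j(t)$.

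\begin{lemma}\label{compact}
$Q(t,s)\in\mathcal K$ for almost every $(t,s)$ with $t>s$.
\end{lemma}

\begin{proof}
All integrands below are strongly continuous, together with their commutators. Their distance in $\N$ to a fixed operator is therefore lower semicontinuous. If they take values in the separable space $\mathcal K$ almost everywhere, they are Bochner measurable, and their integrals lie in $\mathcal K$.

Since $P(s)\in\mathcal K$, the terms of $Q$ which contain $P$ lie in $\mathcal K$. We may thus take $P=0$. Expand each $U_a$ in its Dyson series. Then $J$ and $Q$ are sums, convergent in $\N$, of integrals of the products
\begin{align}
e^{i(t-t_1)\Delta}V_{j_1}(t_1)e^{i(t_1-t_2)\Delta}\cdots V_{j_l}(t_l),\qquad t>t_1>\dots>t_l=s.\label{word}
\end{align}
Let $b$ be the span of $e_{j_1},\dots,e_{j_{l-1}}$, and let $b'=b+\R e_{j_l}$. The coefficient of \eqref{word} in $J$ is
\begin{align*}
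(-i)^l\Big(\sum_{b\subset a\subsetneq c}\mu_a-\sum_{b'\subset a\subsetneq c}\mu_a\Big).
\end{align*}
By \eqref{mobius} it vanishes unless $b'=c$. So in every product which occurs in $Q$, the list $e_{j_1},\dots,e_{j_l}$ splits into two lists, each spanning $c$.

It follows that the vectors $(e_{j_r},t_re_{j_r})$ span $c\oplus c$ for almost every $(t_1,\dots,t_l)\in\R^l$. Indeed, they fail to span exactly on the zero set of a polynomial. They do span if $t_r=0$ on the first list and $t_r=1$ on the second, so this polynomial is not zero.

Fix times for which they span. It remains to show that \eqref{word} lies in $\mathcal K$. By \eqref{mult} and approximation in $W^{k+d+1,1}$, we may assume that the functions $v_{j_r}(t_r,\cdot)$ are Schwartz. Since $e^{-it\Delta}xe^{it\Delta}=x+2tp$, the product equals
\begin{align*}
e^{it\Delta}\Big(\int e^{iq(\eta)}\prod_r\hat v_{j_r}(t_r,\eta_r)\;e^{i(\xi\cdot x+2y\cdot p)}\,d\eta\Big)e^{-is\Delta},
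\end{align*}
where $q$ is a real quadratic form, $\xi=\sum e_{j_r}\otimes\eta_r$ and $y=\sum t_re_{j_r}\otimes\eta_r$. The map $\eta\mapsto(\xi,y)$ is onto $X^c\oplus X^c$. After integration over its fibers, the middle factor is the integral of $e^{i(\xi\cdot x+2y\cdot p)}$ against a Schwartz function of $(\xi,y)$. Such an operator has a Schwartz kernel, and then so does \eqref{word}.
\end{proof}

Next we cut time into periods. Let
\begin{align*}
\EE=L^2\big((0,1);\E(X^c)\big),\quad\SSch=C\big([0,1];\Sch(X^c)\big),\quad\D=C_0^\infty\big((0,1)\times X^c\big).
\end{align*}
$\D$ is dense in $\EE$. Define the norm $\N$ for operators on $\EE$ as before, with $L^2((0,1);\E(X))$ in place of $\E(X)$. From now on we use the symmetric bilinear pairing
\begin{align*}
\langle g,u\rangle=\int_0^1\!\!\int g(1-t,x)u(t,x)\,dx\,dt,\qquad|f\rangle\langle g|u=\langle g,u\rangle f.
\end{align*}
For $f,g\in\SSch$, the operator $|f\rangle\langle g|$ has finite norm by \eqref{rankone}.

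To a kernel with $Z(t+1,s+1)=Z(t,s)$, set equal to zero for $t<s$, we associate the sequence of operators and the generating function
\begin{align*}
(Z_nu)(t)=\int_0^1Z(n+t,s)u(s)\,ds\quad(n\ge0),\qquad Z[\zeta]=\sum_{n\ge0}\zeta^nZ_n.
\end{align*}
We use the notation $Z[\zeta]$ for other sequences too. The operation $*$ becomes convolution of sequences, whose unit we call $\delta$.

By Lemma \ref{decay}, $J$ and $Q$ belong to $\ell^1(\N)$. By Lemma \ref{compact}, $Q(n+\cdot,\cdot)\in L^2((0,1)^2;\mathcal K)$, and this norm dominates $\|Q_n\|_\N$. Approximating by finite sums of tensor products, we get
\begin{align}
Q=F+G,\qquad F_n=\sum_{q=1}^M|f_{n,q}\rangle\langle g_q|,\qquad\sum_n\|G_n\|_\N\le\frac12,\label{split}
\end{align}
where $f_{n,q},g_q\in\D$ and only finitely many $F_n$ are nonzero. Since $\frac12$ can be replaced by any positive number, $Q[\zeta]$ is compact on $\EE$. It is norm continuous for $|\zeta|\le1$. All of this applies to the reversed system as well.

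For $|\zeta|<1$, Lemma \ref{schwartz} shows that $\U[\zeta]$, $D[\zeta]$, $J[\zeta]$ and their transposes with respect to $\langle\cdot,\cdot\rangle$ preserve $\SSch$. By \eqref{reverse} and uniqueness for the Cauchy problem,
\begin{align}
\U_n^T=\U_n^\sharp,\qquad D_n^T=D_n^\sharp,\qquad\U_n\Sop h=\delta_{n0}h\quad(h\in\D).\label{transpose}
\end{align}
Transposing $J[\zeta]\U[\zeta]=\U[\zeta]-D[\zeta]$ gives $\U^\sharp[\zeta]J[\zeta]^T=J^\sharp[\zeta]\U^\sharp[\zeta]$. Therefore
\begin{align}
\big(Q[\zeta]^l\,\U[\zeta]\big)^T=Q^\sharp[\zeta]^l\,\U^\sharp[\zeta],\qquad l\ge0.\label{symmetry}
\end{align}

Call $\zeta$ \emph{accessible} if there are $\zeta_\nu\to\zeta$ with $|\zeta_\nu|<1$ such that $\langle f,\U[\zeta_\nu]g\rangle$ is bounded in $\nu$ for all $f,g\in\D$. By \eqref{transpose}, this notion is the same for the reversed system. Points of the open disc are accessible.

\begin{lemma}\label{access}
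If $P=0$ and $\lambda$ is regular for $K$, then $e^{i\lambda}$ is accessible. If $P=P^c$ and $c$ is non-resonant, then every point of the closed disc is accessible.
\end{lemma}

\begin{proof}
The function $u=\U[\zeta]g$ solves $\Sop u=g$ with $u(0)=\zeta u(1)$. Let $\mathbb P$ be multiplication by $P(t)$ on $L^2(\T\times X^c)$. For $\im z>0$ we get
\begin{align*}
\U[e^{iz}]=-ie^{-izt}\Big((K-z)^{-1}(1-\mathbb P)+(K-i-z)^{-1}\mathbb P\Big)e^{izt}.
\end{align*}
For $g\in\D$, the functions $e^{\pm izt}g$ converge in $C_0^\infty(\T\times X^c)$ as $z\to\lambda$. By the uniform boundedness principle, the exponential factors are therefore harmless. This proves the first statement.

In the second case, $\mathbb P$ projects on the eigenfunctions of $K$, and the eigenvalues form a discrete subset of $\R$. So the operator in parentheses differs from $(K-z)^{-1}(1-P_\lambda)$ by one which is bounded as $z\to\lambda$. If $\lambda\in\Th^c$, then $\lambda$ is regular and $P_\lambda=0$. Otherwise Proposition \ref{LAP} applies.
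\end{proof}

The operator $1-Q[\zeta]$ need not be invertible, because the Weinberg-van Winter equation can have spurious solutions. The next lemma shows that they cannot also solve the Schr\"odinger equation.

\begin{lemma}\label{unique}
Let $\zeta$ be accessible. Suppose $u\in\EE$, $u=Q[\zeta]u$, and $\langle\Sop^\sharp h,u\rangle=0$ for all $h\in\D$, that is, $\Sop u=0$ weakly. Then $u=0$.
\end{lemma}

\begin{proof}
Fix $g\in\D$ and put $\psi_\nu=\U^\sharp[\zeta_\nu]g\in\SSch$. By \eqref{WvW} and \eqref{split},
\begin{align*}
(1-G^\sharp[\zeta_\nu])\psi_\nu=(1+J^\sharp[\zeta_\nu])D^\sharp[\zeta_\nu]g+F^\sharp[\zeta_\nu]\psi_\nu.
\end{align*}
The first term on the right is bounded in $\EE$ by Lemma \ref{decay}, and the second by accessibility. Thus $\psi_\nu$ is bounded in $\EE$.

Take a small closed disc about $1$ which meets the spectra of $Q[\zeta]$ and $Q^\sharp[\zeta]$ at most at $1$. Let $\Pi,\Pi^\sharp$ be the Riesz projections of these operators for this disc. For large $\nu$, let $\Pi_\nu,\Pi_\nu^\sharp$ be those of $Q[\zeta_\nu],Q^\sharp[\zeta_\nu]$. They converge in norm to $\Pi,\Pi^\sharp$ and have the same finite ranks.

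Choose a finite-dimensional subspace of $\D$ which $\Pi^\sharp$ maps bijectively onto $\Ran\Pi^\sharp$. For large $\nu$, $\Pi_\nu^\sharp$ maps it bijectively onto $\Ran\Pi_\nu^\sharp$, with uniformly bounded inverse. So it contains a bounded sequence $h_\nu$ with
\begin{align*}
\Pi_\nu^\sharp(\psi_\nu-h_\nu)=0.
\end{align*}
Pass to a subsequence such that $h_\nu\to h$.

Let $r_\nu=g-\Sop^\sharp h_\nu$, so that $\U^\sharp[\zeta_\nu]r_\nu=\psi_\nu-h_\nu$. For $f\in\D$ we have $f=\U[\zeta_\nu]\Sop f$, and \eqref{symmetry} gives
\begin{align*}
\big\langle r_\nu,Q[\zeta_\nu]^lf\big\rangle=\big\langle Q^\sharp[\zeta_\nu]^l(\psi_\nu-h_\nu),\Sop f\big\rangle,\qquad l\ge0.
\end{align*}
The same identity then holds for the resolvents of these two operators near infinity. By analytic continuation it holds outside the two spectra, which are countable. Integrating around the disc, we get $\langle r_\nu,\Pi_\nu f\rangle=0$. By density we may take $f=u$. Since $\Pi u=u$, the limit $\nu\to\infty$ gives
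\begin{align*}
0=\langle g-\Sop^\sharp h,u\rangle=\langle g,u\rangle.
\end{align*}
As $g$ was arbitrary, $u=0$.
\end{proof}

Call a sequence of operators on $\EE$ \emph{admissible} if it has the form
\begin{align*}
\Omega*D+\Omega',\qquad\Omega,\Omega'\in\ell^1(\N).
\end{align*}
Admissible sequences are bounded in $\N$. They form a left module over $\ell^1(\N)$. Hence the scalar sequences $\sigma\in\ell^1$ for which $\sigma*\U$ is admissible form an ideal of the convolution algebra $\ell^1$.

\begin{proposition}\label{ideal}
If $\zeta$ is accessible, there is a scalar sequence $\sigma\in\ell^1$ such that $\sigma[\zeta]\ne0$ and $\sigma*\U$ is admissible.
\end{proposition}

\begin{proof}
Let $\Sigma=\delta+G+G*G+\dots\in\ell^1(\N)$. Choose $f_0,g_0\in\D$ with $\langle g_0,f_0\rangle=1$, and put $Y_q=|f_0\rangle\langle g_q|\,\U$ for $1\le q\le M$. Write $\equiv$ for equality modulo admissible sequences. By \eqref{WvW} and \eqref{split},
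\begin{align}
\U\equiv\Sigma*F*\U=\sum_q\Sigma*\big(|f_{\cdot,q}\rangle\langle g_0|\big)*Y_q.\label{reduction}
\end{align}
Let $u_q=\Sigma*f_{\cdot,q}\in\ell^1(\EE)$. Multiply \eqref{reduction} on the left by $|f_0\rangle\langle g_r|$, or by $|f_0\rangle\langle\Sop^\sharp h|$ with $h\in\D$. In the second case the left side becomes $\delta\,|f_0\rangle\langle h|$ by \eqref{transpose}, and this is admissible. We obtain
\begin{align*}
Y_r-\sum_q\langle g_r,u_q\rangle*Y_q\equiv0\quad(1\le r\le M),\qquad\sum_q\langle\Sop^\sharp h,u_q\rangle*Y_q\equiv0\quad(h\in\D).
\end{align*}
This is a linear system for $Y_1,\dots,Y_M$ with scalar coefficients in $\ell^1$.

We claim that its matrix of generating functions has rank $M$ at $\zeta$. Let $\beta\in\mathbb C^M$ be annihilated by all the rows, and put $u=\sum\beta_qu_q[\zeta]$. The first $M$ rows say that $\langle g_r,u\rangle=\beta_r$. Thus
\begin{align*}
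(1-G[\zeta])u=\sum_q\beta_qf_{\cdot,q}[\zeta]=F[\zeta]u,
\end{align*}
that is, $u=Q[\zeta]u$. The other rows say that $\Sop u=0$ weakly. Lemma \ref{unique} gives $u=0$, so $\beta=0$.

Choose $M$ rows which are independent at $\zeta$, and let $\sigma\in\ell^1$ be their determinant. Then $\sigma[\zeta]\ne0$. By Cramer's rule $\sigma*Y_q\equiv0$ for all $q$, and \eqref{reduction} gives $\sigma*\U\equiv0$.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}

We argue by induction on $\dim c$, for the given and the reversed system together. The case $c=0$ is trivial, so we may assume \eqref{IH}.

First we count the bound states. Take $P=0$. The thresholds are regular, so they are not eigenvalues, and all bound states are Schwartz by Lemma \ref{schwartz}. Suppose $P^c$ has infinite rank. By Theorem \ref{MSthm} and $2\pi$-periodicity, there are eigenvalues $\lambda_\nu$ of $K$ which converge to some $\tau\in\Th^c$. Let $u_\nu(t)=U(t,0)\phi_\nu$ be corresponding solutions, so that $u_\nu(t-l)=e^{il\lambda_\nu}u_\nu(t)$ for integers $l$. By \eqref{WvW},
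\begin{align*}
u_\nu(t)=D(t,-l)u_\nu(-l)+\int_{-l}^tJ(t,s)u_\nu(s)\,ds.
\end{align*}
Let $l\to\infty$ and use Lemma \ref{decay}. On $(0,1)$ we get $u_\nu=J[e^{i\lambda_\nu}]u_\nu$, and hence $u_\nu=Q[e^{i\lambda_\nu}]u_\nu$.

Normalize $\|u_\nu\|_\EE=1$. The operators $Q[e^{i\lambda_\nu}]$ converge in norm to the compact operator $Q[e^{i\tau}]$. So a subsequence of $u_\nu$ converges to some $u\ne0$ with $u=Q[e^{i\tau}]u$ and $\Sop u=0$ weakly. This contradicts Lemmas \ref{access} and \ref{unique}. Thus $P^c$ has finite rank.

Now take $P=P^c$. We conclude by Wiener's lemma, whose use for dispersive estimates goes back to Beceanu \cite{Beceanu} and Beceanu-Goldberg \cite{BG}. Every maximal ideal of the algebra $\ell^1$ of one-sided sequences has the form $\{\sigma:\sigma[\zeta]=0\}$ with $|\zeta|\le1$. By Lemma \ref{access} and Proposition \ref{ideal}, the ideal of those $\sigma$ for which $\sigma*\U$ is admissible lies in none of them. Hence it contains $\delta$. So $\U$ is admissible, and
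\begin{align*}
\sup_n\|\U_n\|_\N<\infty.
\end{align*}

It remains to pass to fixed times. By periodicity and \eqref{local}, we may assume $-1<s\le0$ and $n+1\le t<n+2$ with $n\ge1$. Then
\begin{align*}
\U(t,s)\psi=\int_0^1\U(t,n+r)\,\big[\U_n\big(\U(\cdot,s)\psi\big)\big](r)\,dr.
\end{align*}
The two outer propagators run over times at most $2$, so they are bounded in $\N$. By the Leibniz rule, $\|\U(t,s)\|_\N\lesssim1$. Finally,
\begin{align*}
U(t,s)-\U(t,s)=(1-e^{s-t})U(t,s)P(s)
\end{align*}
is bounded in $\N$ by \eqref{rankone}, since the bound states evolve in a bounded subset of $\Sch$. This proves \eqref{mainest}. \qed

\section{Proof of Theorem \ref{intro2}}

Assume that every $c\ne a_{\max}$ is non-resonant. By Theorem \ref{mainthm}, \eqref{IH} holds for every $c$, including $a_{\max}$. We prove by induction that each $H^c$ is asymptotically complete, in the notation of Section \ref{prelim}. By \eqref{reverse} it suffices to treat $t\to+\infty$.

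Existence follows by Cook's method. Let $a\subsetneq c$, $\phi\in\Ran P^a$, $h\in\Sch(X^c\ominus X^a)$, and $e_j\in c\setminus a$. Let $e$ be the unit vector along the projection of $e_j$ on $c\ominus a$. The norm of $e^{it\Delta}h$, taken in $L^\infty$ in $e\cdot x$ with values in $L^2$ of the other variables, is $O(t^{-d/2})$. Hence
\begin{align}
\|v(e_j\cdot x)U_a(t,0)(\phi\otimes h)\|_{L^2}\lesssim t^{-d/2}\|v\|_{L^2}.\label{cook}
\end{align}
Thus $W_a^+$ exists. It is a partial isometry, so its range is closed.

If $a\ne b$, we may assume that some $e_j$ lies in $b\setminus a$. States in the channel $b$ remain in a region $|e_j\cdot x|\le R$, up to an error which tends to zero as $R\to\infty$, uniformly in $t$. States in the channel $a$ leave this region by \eqref{cook}. So the ranges are orthogonal. Let $\mathcal R$ be their sum. It is closed and contains $\Ran P^c$.

We turn to completeness. Take $P=0$, and take $k$ even with $2k>\dim X$. Let $\lambda$ be neither a threshold nor an eigenvalue of $K$. It is regular by Proposition \ref{LAP}. Apply Lemma \ref{access} and Proposition \ref{ideal} to the reversed system. We get $\sigma\in\ell^1$ and $\Omega,\Omega'\in\ell^1(\N)$ with
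\begin{align}
\sigma[e^{i\lambda}]\ne0,\qquad\sigma*\U^\sharp=\Omega*D^\sharp+\Omega'.\label{structure}
\end{align}

Let $\psi\in\Sch(X^c)$ and $g(s)=U(s,0)\psi$ for $0\le s\le1$. The proof of Lemma \ref{dual} applies to operators on $\EE$ and gives
\begin{align*}
|\langle g,\Omega_nu\rangle|\lesssim\|\Omega_n\|_\N\|u\|_{L^2((0,1)\times X^c)},\qquad u\in\SSch.
\end{align*}
So $\langle g,\Omega_nu\rangle=\langle f_n,u\rangle$ with $\sum\|f_n\|_{L^2}<\infty$. In the same way $\Omega'$ gives a summable sequence $f_n'$. Transposing \eqref{structure}, we obtain an identity in $L^2((0,1)\times X^c)$:
\begin{align}
\sum_{l\le n}\sigma_l\,\U_{n-l}\,g=\sum_{l\le n}D_{n-l}f_l+f_n'.\label{L2identity}
\end{align}

For $l<n$ we have $(\U_{n-l}g)(t)=U(n+t,0)U(0,1)^l\psi$. So the left side of \eqref{L2identity} is $U(n+t,0)\psi_\sigma+o(1)$ as $n\to\infty$, where
\begin{align*}
\psi_\sigma=\sum_l\sigma_lU(0,1)^l\psi=\sigma[U(0,1)]\psi.
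\end{align*}
Put $f(l+s)=f_l(s)$ for $0<s<1$. Then $f\in L^1((0,\infty);L^2)$, and the sum on the right side of \eqref{L2identity} is $\int_0^{n+t}D(n+t,s)f(s)ds$. With $\psi_a=\mu_a\int_0^\infty U_a(0,s)f(s)ds$, we conclude that
\begin{align*}
\int_n^{n+1}\Big\|U(t,0)\psi_\sigma-\sum_{a\subsetneq c}U_a(t,0)\psi_a\Big\|_{L^2}^2dt\to0.
\end{align*}
Each $H^a$ in this sum is complete by induction. Tensoring with the free evolution gives
\begin{align*}
U_a(t,0)\psi_a=\sum_{b\subset a}U_b(t,0)(P^b\otimes1)\psi_{ab}+o(1)
\end{align*}
for some $\psi_{ab}\in L^2(X^c)$. Hence $\psi_\sigma=\sum_{a,b}W_b^+\psi_{ab}\in\mathcal R$.

Now let $\phi\perp\mathcal R$. Since $\psi\in\Sch$ was arbitrary, $\sigma[U(0,1)]^*\phi=0$. So the spectral measure of $\phi$ for the unitary operator $U(0,1)$ vanishes near $e^{i\lambda}$. This holds for all $\lambda$ outside a countable set. The measure is therefore pure point, so $\phi\in\Ran P^c\subset\mathcal R$ and $\phi=0$. This proves completeness.

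If $a_{\max}$ is also non-resonant, Theorem \ref{mainthm} applies to it, and $P^{a_{\max}}$ has finite rank. For $t\ge s$ and $u,\psi\in\Sch(X)$, \eqref{reverse} and Lemma \ref{dual} give
\begin{align*}
\Big|\int u\,U(t,s)\psi\Big|=\Big|\int\psi\,U^\sharp(-s,-t)u\Big|\lesssim\|\psi\|_{W^{k,1}}\|\langle\xi\rangle^{-k}\hat u\|_{L^1}.
\end{align*}
By duality this is \eqref{momentum}. The case $t<s$ follows from \eqref{reverse}. \qed

\section{Estimates for almost all coupling constants}

Theorem \ref{intro1} follows from Theorem \ref{intro2} and the next proposition. The proof uses Kolmogorov's inequality for functions with positive imaginary part, as in the fractional moment method \cite{AM}. It works because a threshold of the subsystem $a$ does not move when we vary a coupling outside $a$.

\begin{proposition}\label{generic}
In the setting of Theorem \ref{intro1}, for almost every $\kappa$, every $c$ is non-resonant.
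\end{proposition}

\begin{proof}
Fix $a\subsetneq c$. It suffices to show that, for almost every $\kappa$, all eigenvalues of $K^a(\kappa)$ are regular for $K^c(\kappa)$. Choose $e_j\in c\setminus a$ and put $w=w_j(t,e_j\cdot x)$. Then $K^c(\kappa)=K_*+\kappa_jw$, where $K_*$ and $K^a(\kappa)$ do not depend on $\kappa_j$.

Let $\im z>0$ and $0\ne g\in C_0^\infty(\T\times X^c)$. For $\im s\ge0$ put
\begin{align*}
u_s=(K_*-sw-z)^{-1}g,\qquad\varphi(s)=(g,u_s).
\end{align*}
The function $\varphi$ is bounded and holomorphic on the closed upper half-plane, and
\begin{align*}
\im\varphi(s)=\im s\,\|w^{1/2}u_s\|^2+\im z\,\|u_s\|^2>0.
\end{align*}
At $s=i$ this gives $\|w^{1/2}u_i\|^2\le|\varphi(i)|\le\|w^{-1/2}g\|\,\|w^{1/2}u_i\|$. So $|\varphi(i)|\le\|w^{-1/2}g\|^2$. The real part of $(-i\varphi)^{1/2}$ is bounded, harmonic, and at least $|\varphi/2|^{1/2}$. Poisson's formula at $s=i$ and polarization give, uniformly in $z$,
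\begin{align}
\int\big|\big(f,(K^c(\kappa)-z)^{-1}g\big)\big|^{1/2}\frac{d\kappa_j}{1+\kappa_j^2}\lesssim\|w^{-1/2}f\|+\|w^{-1/2}g\|.\label{fractional}
\end{align}

We need one sequence $\epsilon_\nu$ for all test functions. Let $n=\dim X^c$. For each integer $L\ge1$ take $\chi_L\in C_0^\infty((-2L,2L)^n)$ equal to $1$ on $[-L,L]^n$. Put
\begin{align*}
g_{L,q}=\chi_L(x)e^{2\pi i(q_0t+q'\cdot x/4L)},\qquad q=(q_0,q')\in\mathbb Z^{1+n}.
\end{align*}
The number $C_L=\|w^{-1/2}g_{L,q}\|$ does not depend on $q$. Define
\begin{align*}
\Psi_\nu(\kappa,\tau)=\sum_{L,q,r}\frac{\big|\big(g_{L,q},(K^c(\kappa)-\tau-i/\nu)^{-1}g_{L,r}\big)\big|^{1/2}}{2^LC_L\langle q\rangle^{n+2}\langle r\rangle^{n+2}}.
\end{align*}
Every test function is, for some $L$, a series in the $g_{L,q}$ with rapidly decreasing coefficients. So $\tau$ is regular for $K^c(\kappa)$ if $\liminf_\nu\Psi_\nu(\kappa,\tau)<\infty$. By \eqref{fractional} and Fatou's lemma, this holds for almost every $\kappa_j$ when $\tau$ and the other couplings are fixed.

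Let $\mathcal B$ be the set of $\kappa$ for which $\liminf_\nu\Psi_\nu(\kappa,\tau)=\infty$ at some eigenvalue $\tau$ of $K^a(\kappa)$. On a line parallel to the $\kappa_j$ axis these eigenvalues form a fixed countable set. So $\mathcal B$ meets every such line in a null set.

Finally, $\tau$ is an eigenvalue exactly when $\nu^{-1}(g,(K^a(\kappa)-\tau-i/\nu)^{-1}g)$ has a nonzero limit for some $g$ in a fixed countable dense set. Thus $\mathcal B$ is the projection of a Borel set of pairs $(\kappa,\tau)$, and is Lebesgue measurable. By Fubini's theorem it is a null set.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stark}]
Since $\mathbf E$ has mean zero, there is a periodic function $\gamma$ with $\gamma''=\mathbf E$. Make the Kramers-Henneberger substitution
\begin{align*}
\psi(t,x)=e^{i\theta(t)+i\sum q_i\gamma'(t)\cdot x_i}\,\tilde\psi\Big(t,x_1-\frac{q_1}{m_1}\gamma(t),\dots,x_N-\frac{q_N}{m_N}\gamma(t)\Big),
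\end{align*}
with $\theta'=-|\gamma'|^2\sum q_i^2/2m_i$. It is unitary and periodic up to a scalar phase. It removes the field from the Hamiltonian and from all cluster Hamiltonians. It replaces $v_{il}(y)$ by $v_{il}\big(y+(q_i/m_i-q_l/m_l)\gamma(t)\big)$, and likewise $w_{il}$. The new potentials satisfy the hypotheses of Theorem \ref{intro1}.
\end{proof}

\section{Proof of the limiting absorption principle}\label{LAPsection}

This section proves Proposition \ref{LAP} by known methods. The commutator estimate is a form of the one in \cite{MS}, and is proved by the induction of \cite{FH}. The resolvent bound follows the energy method of \cite{Gerard}.

We drop the superscript $c$ and let $V$ be the total potential. Put $\mathcal C=C^\infty(\T;\Sch)$ and $\Hone=L^2(\T;H^1)$. Let $\A=\frac12(x\cdot p+p\cdot x)$, and denote $i[\,\cdot\,,\A]$ by a prime. Then $V',V'',V'''$ are bounded, and
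\begin{align*}
K'=2p^2-x\cdot\nabla V\ge2p^2-C
\end{align*}
is a form on $\Hone$. Let $E_\eta(\lambda)$ be the spectral projection of $K$ on $\{s:|s-\lambda|\ge\eta\}$.

We recall that $\chi(K-i)^{-1}$ is compact if $\chi$ is bounded and tends to zero as $|x|\to\infty$, uniformly in $t$ \cite{Yajima}. Indeed, one reduces to $V=0$ and $\chi\in C_0^\infty(X^c)$. The operator is then the direct sum of the compact operators $\chi(p^2+2\pi l-i)^{-1}$, whose norms tend to zero as $|l|\to\infty$.

\begin{lemma}\label{mourre}
Under the assumption of Proposition \ref{LAP} on the subsystems, the following hold.

\noindent(a) If $\lambda\notin\Th^c$, then $K'\ge\gamma-CE_\eta(\lambda)-CP_\lambda$ for some $\gamma,\eta,C>0$.

\noindent(b) Suppose also that $P^c$ has finite rank and range in $\Sch$. For every $\lambda$ and $\delta>0$, $K'\ge-\delta-CE_\eta(\lambda)$ for some $\eta,C>0$.
\end{lemma}

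\begin{proof}
Since $E_\eta(\lambda)\le E_{\eta/2}(\mu)$ for $|\mu-\lambda|<\eta/2$, the constants in (a) can be taken uniform on compact sets free of thresholds and eigenvalues. Those in (b) can be taken uniform on $\R$, because conjugation by $e^{2\pi it}$ shifts $K$ by $2\pi$ and preserves $K'$.

Both statements are trivial for $c=0$, and we use induction. For $a\subsetneq c$, the operator $K_a=K-I_a$ is the direct integral of $K^a+|\xi|^2$ over $\xi\in X^c\ominus X^a$. The fibers of $K_a'$ are $(K^a)'+2|\xi|^2$. By (b) for $a$,
\begin{align}
K_a'\ge\gamma_0-C\,\mathbf 1(|K_a-\lambda|\ge\eta)\label{fiber}
\end{align}
with any $\gamma_0<0$. If $\lambda$ is at distance $r>0$ from the closed set $\Th^c$, then \eqref{fiber} holds with some $\gamma_0>0$. To see this, use (b) with $\delta=r/2$ where $|\xi|^2\ge r/2$, and (a) at the point $\lambda-|\xi|^2$ on the other fibers.

Let $u_\nu\to0$ weakly in $\Hone$, with $E_\eta(\lambda)u_\nu\to0$ for every $\eta>0$. We claim that
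\begin{align}
\liminf\big((u_\nu,K'u_\nu)-\gamma_0\|u_\nu\|^2\big)\ge0.\label{weyl}
\end{align}
Put $h_\nu=(\lambda-i)(K-i)^{-1}u_\nu$. Then $u_\nu-h_\nu\to0$ and $(K-\lambda)h_\nu\to0$. Also
\begin{align*}
\nabla h_\nu=(K-i)^{-1}\big((\lambda-i)\nabla u_\nu-(\nabla V)h_\nu\big).
\end{align*}
By compactness, $\chi u_\nu$, $\chi h_\nu$ and $\chi\nabla h_\nu$ tend to zero for every $\chi$ as above.

Take a smooth partition $\sum_{a\subsetneq c}\chi_a^2=1$, homogeneous of degree zero for $|x|\ge1$, such that $|e_j\cdot x|\gtrsim|x|$ on that part of the support of $\chi_a$ for all $e_j\in c\setminus a$. Then $(K_a-\lambda)\chi_ah_\nu\to0$, and the IMS formula gives
\begin{align*}
(u_\nu,K'u_\nu)=\sum_a(\chi_au_\nu,K_a'\chi_au_\nu)+o(1).
\end{align*}
Now \eqref{fiber} implies \eqref{weyl}.

If (a) fails, there are unit vectors $u_\nu$ with
\begin{align*}
(u_\nu,K'u_\nu)+\nu\|E_{1/\nu}(\lambda)u_\nu\|^2+\nu\|P_\lambda u_\nu\|^2\le\gamma_0/2,
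\end{align*}
where $\gamma_0>0$. They are bounded in $\Hone$. Their weak limit points lie in the range and in the kernel of $P_\lambda$, so they vanish. This contradicts \eqref{weyl}.

If (b) fails, we get in the same way unit vectors with $(u_\nu,K'u_\nu)\le-\delta$ and $E_{1/\nu}(\lambda)u_\nu\to0$. A subsequence converges weakly in $\Hone$ to some $\phi\in\Ran P_\lambda\subset\mathcal C$. Since $(\phi,K'\phi)=0$,
\begin{align*}
(u_\nu,K'u_\nu)=\big(u_\nu-\phi,K'(u_\nu-\phi)\big)+o(1).
\end{align*}
This contradicts \eqref{weyl} for $u_\nu-\phi$ with $\gamma_0=-\delta/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{LAP}]
By Theorem \ref{MSthm} and Lemma \ref{schwartz}, $P_\lambda$ has finite rank and range in $\mathcal C$. So we may assume $P_\lambda g=0$. Let $u=(K-\lambda-i\epsilon)^{-1}g$. Since $(e^{-isK}g)(t)=U(t,t-s)g(t-s)$, Lemma \ref{schwartz} shows that $u\in\mathcal C$. For large $R$ put
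\begin{align*}
\Lambda=(1+i\A/R)^{-1},\qquad h=\Lambda u,\qquad\Phi(s)=\arctan(s/R)-\frac\pi2\le0.
\end{align*}
It suffices to bound $\|h\|$ uniformly in $\epsilon$ for one value of $R$. Below, $C$ is independent of $R$ and $\epsilon$, and dots denote derivatives of $\Phi$. Note that $\dot\Phi(\A)=R^{-1}\Lambda^*\Lambda$. The equation for $u$ gives
\begin{align}
\big(u,i[K,\Phi(\A)]u\big)=-2\im\big(g,\Phi(\A)u\big)+2\epsilon\big(u,\Phi(\A)u\big)\le C\|h\|.\label{upper}
\end{align}

For a lower bound, let $G_r=(\A+ir)^{-1}$. Then
\begin{align*}
\Phi(\A)+\frac\pi2=\frac12\int_R^\infty(G_r+G_{-r})\,dr.
\end{align*}
From $p\A=(\A-i)p$ we get $\|ph\|\le\|\Lambda pu\|$, $\|\Lambda^*h\|_{\Hone}\le2\|h\|_{\Hone}$, and
\begin{align*}
i[p^2,\Phi(\A)]=\sum_lp_l\Big(\int_{-1}^1\dot\Phi(\A+is)\,ds\Big)p_l\ge\Big(2-\frac CR\Big)\sum_lp_l\dot\Phi(\A)p_l.
\end{align*}
Iterating $i[V,G_r]=-G_rV'G_r$ gives
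\begin{align*}
i[V,\Phi(\A)]=V'\dot\Phi(\A)+\frac i2V''\ddot\Phi(\A)+\frac12\int_{|r|\ge R}G_rV'''G_r^3\,dr.
\end{align*}
Since $\|(\A\pm iR)G_r\|\le1$ for $|r|\ge R$, it follows that
\begin{align*}
(\A+iR)\,i[V,\Phi(\A)]\,(\A-iR)=RV'+O(1)
\end{align*}
in operator norm. Combining these estimates with \eqref{upper}, we get
\begin{align}
(h,K'h)\le CR\|h\|+\frac CR\|h\|_{\Hone}^2.\label{energy}
\end{align}

Take $\chi\in C_0^\infty((\lambda-\eta,\lambda+\eta))$ with $0\le\chi\le1$ and $\chi=1$ near $\lambda$. By Lemma \ref{mourre}(a) and $K'\ge2p^2-C$, there is $\gamma_1>0$ with
\begin{align}
\gamma_1\|h\|_{\Hone}^2\le(h,K'h)+C\big(h,(1-\chi(K))h\big)+C\|P_\lambda h\|^2.\label{coercive}
\end{align}
Since $P_\lambda u=0$, we have $\|P_\lambda h\|=R^{-1}\|P_\lambda\A h\|\le CR^{-1}\|h\|$. Next,
\begin{align*}
\big(h,(1-\chi(K))h\big)=\big(h,\Lambda(1-\chi(K))u\big)+\frac1R\big(\Lambda^*h,i[\chi(K),\A]h\big).
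\end{align*}
The first term is at most $C\|h\|$ by the spectral theorem. For the second, note that $e^{isK}$ grows at most linearly on $\Hone$, and that $K'$ is a bounded form there. By Duhamel's formula, the form $[e^{isK},\A]$ is $O(\langle s\rangle^3)$ on $\Hone$. This is first checked on $\mathcal C$, which is dense in $D(\A)\cap\Hone$. By Fourier inversion, $[\chi(K),\A]$ is a bounded form on $\Hone$. So the second term is at most $CR^{-1}\|h\|_{\Hone}^2$.

Inserting these bounds and \eqref{energy} in \eqref{coercive} gives
\begin{align*}
\gamma_1\|h\|_{\Hone}^2\le CR\|h\|+\frac CR\|h\|_{\Hone}^2.
\end{align*}
For large fixed $R$ this bounds $\|h\|$ uniformly in $\epsilon$. Finally, $|(f,u)|\le\|(1-i\A/R)f\|\,\|h\|$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Adachi} T. Adachi, Scattering theory for $N$-body quantum systems in a time-periodic electric field, Funkcial. Ekvac. 44 (2001).

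\bibitem{AM} M. Aizenman, S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, Comm. Math. Phys. 157 (1993).

\bibitem{Beceanu} M. Beceanu, New estimates for a time-dependent Schr\"odinger equation, Duke Math. J. 159 (2011).

\bibitem{BG} M. Beceanu, M. Goldberg, Schr\"odinger dispersive estimates for a scaling-critical class of potentials, Comm. Math. Phys. 314 (2012).

\bibitem{CDGMZ} J. Chong, X. Dong, M. Grillakis, M. Machedon, Z. Zhao, Global uniform in $N$ estimates for solutions of a system of Hartree-Fock-Bogoliubov type in the case $\beta<1$, arXiv preprint, March 2022.

\bibitem{CGMZ} J. Chong, M. Grillakis, M. Machedon, Z. Zhao, Global estimates for the Hartree-Fock-Bogoliubov equations, Comm. Partial Differential Equations 46 (2021), arXiv:2008.01753.

\bibitem{Faddeev} L. D. Faddeev, Mathematical aspects of the three-body problem in the quantum scattering theory, Israel Program for Scientific Translations, 1965.

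\bibitem{FH} R. Froese, I. Herbst, A new proof of the Mourre estimate, Duke Math. J. 49 (1982).

\bibitem{Gerard} C. G\'erard, A proof of the abstract limiting absorption principle by energy estimates, J. Funct. Anal. 254 (2008).

\bibitem{Graf} G. M. Graf, Asymptotic completeness for $N$-body short-range quantum systems: a new proof, Comm. Math. Phys. 132 (1990).

\bibitem{Hagedorn} G. A. Hagedorn, Asymptotic completeness for classes of two, three, and four particle Schr\"odinger operators, Trans. Amer. Math. Soc. 258 (1980).

\bibitem{Hong} Y. Hong, Strichartz estimates for $N$-body Schr\"odinger operators with small potential interactions, Discrete Contin. Dyn. Syst. 37 (2017).

\bibitem{Howland} J. S. Howland, Scattering theory for Hamiltonians periodic in time, Indiana Univ. Math. J. 28 (1979).

\bibitem{IO} R. J. Iorio, M. O'Carroll, Asymptotic completeness for multi-particle Schroedinger Hamiltonians with weak potentials, Comm. Math. Phys. 27 (1972).

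\bibitem{Kor} E. L. Korotyaev, Scattering theory for a three-particle system with two-body interactions periodic in time, Theoret. and Math. Phys. 62 (1985).

\bibitem{MS} J. S. M\o ller, E. Skibsted, Spectral theory of time-periodic many-body systems, Adv. Math. 188 (2004), 137--221.

\bibitem{Nak} S. Nakamura, Asymptotic completeness for three-body Schr\"odinger equations with time-periodic potentials, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 33 (1986).

\bibitem{Sigal} I. M. Sigal, Scattering theory for many-body quantum mechanical systems, Lecture Notes in Math. 1011, Springer, 1983.

\bibitem{SS} I. M. Sigal, A. Soffer, The $N$-particle scattering problem: asymptotic completeness for short-range systems, Ann. of Math. 126 (1987).

\bibitem{Sk} E. Skibsted, Finite energy subspace for time-periodic Schr\"odinger operators, arXiv:2602.05719.

\bibitem{vW} C. van Winter, Theory of finite systems of particles I. The Green function, Mat.-Fys. Skr. Danske Vid. Selsk. 2 (1964).

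\bibitem{Weinberg} S. Weinberg, Systematic solution of multiparticle scattering problems, Phys. Rev. 133 (1964).

\bibitem{Yajima} K. Yajima, Scattering theory for Schr\"odinger equations with potentials periodic in time, J. Math. Soc. Japan 29 (1977).

\end{thebibliography}

\end{document}
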